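\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\def\Fm{{\mathbb F}}
\def\Pm{{\mathbb P}}
\def\Am{{\mathbb A}}
\def\Qm{{\mathbb Q}}
\def\Zm{{\mathbb Z}}
\def\AC{{\mathcal A}}
\def\OC{{\mathcal O}}
\def\NC{{\mathcal N}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Stab}{Stab}
\def\rem{\smallskip\noindent\textit{Remark: }}

\begin{document}

\title[Surfaces with infinite pro-$p$ fundamental group]
{Construction of projective surfaces with infinite pro-$p$ fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

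\begin{abstract}
Let $p$ be a prime. Smooth projective varieties in characteristic $p$ often have an infinite tower of
\'etale covers of $p$-power degree, but in the classical examples they also have covers whose degrees
involve infinitely many other primes. We construct a smooth projective surface over $\Fm_p$ whose
geometric \'etale fundamental group is an infinite pro-$p$ group. It comes from a wildly ramified cover
of the plane, pulled back from Lang's isogeny with coefficients in the algebra of a finitely presented
nilsemigroup. In particular, the finiteness of a fundamental group cannot be tested on the prime-to-$p$
quotients of its open subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The problem of describing the fundamental groups of smooth projective varieties makes sense in every
characteristic. By Serre \cite{Ser}, every finite group occurs. Over an algebraically closed field of
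characteristic $p$ the group is finitely presented \cite{ESS}, and its maximal prime-to-$p$ quotient obeys
restrictions similar to those on K\"ahler groups \cite{Ara}. The part at $p$ is less well understood. It can,
for instance, prevent a variety from lifting to characteristic zero \cite{ESSt}.

A basic question is whether the part at $p$ can be infinite on its own. Infinite pro-$p$
\emph{quotients} are common. However, a quotient $\Zm_p$ forces the Albanese variety to be non-zero, and
then every prime occurs. Likewise, a tower coming from a finitely generated linear group is accompanied
by the congruence quotients of that group at other places.

We know of no earlier example in which the whole group is an infinite pro-$p$ group, and we do not know
to whom the question should be attributed. The closest constructions we know concern other settings.
Chenal \cite{Che} gives a proper arithmetic surface whose fundamental group has an infinite pro-$2$
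quotient. Hu and Wu \cite{HW} give complex projective surfaces whose topological fundamental group is
infinite and whose \'etale fundamental group is trivial.

We answer the question in every positive characteristic: \emph{for every prime $p$, there is a smooth
projective surface over $\Fm_p$ whose geometric \'etale fundamental group is an infinite pro-$p$ group}
(Theorem \ref{thm-main}). We say nothing about characteristic zero.

We start from a finitely presented $\Fm_p$-algebra $R$ and a product $A$ of elementary matrices with
entries in $R\otimes\overline\Fm_p(\Pm^3)$. Each finite quotient of $R$ gives a cover of $\Pm^3$, defined by
Lang's equation $g^{(q)}=gA$. We choose the zeros and poles of $A$ so that, away from one point, all these
covers have inertia groups of bounded size. After restriction to a plane, the covers therefore become \'etale over
one fixed surface. It remains to choose $R$.
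\begin{itemize}
\item One may first try a commutative algebra such as $\Fm_p[t]$. The powers of the ideal $(t)$ give an
infinite tower of $p$-covers, but the other maximal ideals give special linear groups over larger and
larger fields. Every infinite finitely generated commutative algebra has this defect.
\item We need instead an algebra whose finite quotients are all local and have unbounded size. The infinite
finitely presented nilsemigroup of Ivanov-Pogodaev and Kanel-Belov \cite{IK} provides one. We must then
show that our surface has no other covers which could introduce new primes.
\end{itemize}
For this last point we use a second plane in $\Pm^3$, along which $A=1$. Its preimage is a union of copies
of $\Pm^2$ glued along lines. Grothendieck's Lefschetz and connectedness theorems then bound the
fundamental group by an amalgam of finite $p$-groups, and this amalgam is a quotient of a Steinberg group
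of $R$.

Several ideas come from earlier work. Pulling back Lang's isogeny \cite{Lan} along a product of root
subgroups is Nori's way of constructing covers of the affine line \cite{Nor}. Degenerating a cover to a
union of copies of its base goes back to Harbater \cite{Har}. The use of connectedness theorems to control
inertia groups follows \cite{FL}. Our amalgams are variants of the Kac--Moody--Steinberg groups of
\cite{EJ}. The theorem of \cite{IK} has a long proof, and we use only its statement, in \S\ref{para-main}.

\section{Lang torsors over projective space}

Throughout, $k=\overline\Fm_p$ and $\ell$ is a prime different from $p$. Varieties are over $k$ unless
stated otherwise, and points are closed points.

\subsection{Amalgams indexed by a tournament}

Fix a tournament on $\Omega=\{0,\dots,\nu-1\}$, with $\nu\geq2$. Thus for $i\neq j$ exactly one of $i\to j$
and $j\to i$ holds, and $i\to i$ never holds. Fix also non-zero $\Fm_p$-vector spaces $E_i$, for
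$i\in\Omega$, of dimensions $d_i\leq D$.

\begin{nota}\label{nota-const}
Put
$$N=\prod_{l=1}^{\nu D}(p^{2l}-1),\qquad m=N^2-p^2 .$$
Choose a power $r\geq N$ of $p$ with $r\equiv p \bmod m$, and put $q=r^\nu$.
\end{nota}

The integer $m$ is prime to $pN$. Consequently
\begin{equation}\label{eq-coprime}
m \text{ is prime to } p^l\pm1 \text{ and to } r^l\pm1 \quad\text{for } 1\leq l\leq\nu D.
\end{equation}

\begin{defin}
A \emph{representation} $\rho$ consists of a finite $\Fm_p$-algebra $B$ and linear maps $\rho:E_i\to B$
such that $\rho(E_i)\rho(E_j)=0$ unless $i\to j$.
\end{defin}

For $J\subset\Omega$ consider the algebra $\Lambda_J=\Fm_p\oplus\Lambda_J^+$, where
$$\Lambda_J^+=\bigoplus_{i\in J}E_i\ \oplus\bigoplus_{i,j\in J,\ i\to j}E_i\otimes E_j .$$
The product $E_i\times E_j\to E_i\otimes E_j$ is the tensor product when $i\to j$, and all other products
in $\Lambda_J^+$ vanish. Sending $E_l$ to zero for $l\notin J$ gives a representation $\alpha_J$ in $\Lambda_J$.
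If $|J|\leq2$, every representation $\rho$ extends to an algebra homomorphism $\rho:\Lambda_J\to B$.

\begin{nota}
Put $G_J=1+\Lambda_J^+\otimes\Fm_q$ and $G_i=G_{\{i\}}$. For a representation $\rho$, let
$Q_\rho\subset(B\otimes\Fm_q)^\times$ be the subgroup generated by the $\rho(G_i)$. Let $\Gamma_\rho$ be the
quotient of the free product of all the $G_i$ by the normal closure of the kernels of the maps
$G_i*G_j\to Q_\rho$, for $i\neq j$.
\end{nota}

Note that $G_J$ is a $p$-group, generated by the $G_i$ with $i\in J$, and that its abelianization is
$\prod_{i\in J}G_i$.

\subsection{The covers and their inertia}

Let $a$ be one of the four homogeneous coordinates on $\Pm^3$. Choose linear forms
$s_0,\dots,s_{\nu-1},\lambda_0,\dots,\lambda_N$ in the other three coordinates, any three of them independent. Put
$$D_i=\{s_i=0\},\qquad Z=\{a=0\},\qquad \Pi=\{a=\lambda_0\}.$$
The planes $D_i$ have a common point $o$, which lies neither on $Z$ nor on $\Pi$. Every other point lies on
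at most two of the $D_i$. Define rational functions
$$f_i=a^{p^i}\,\lambda_1\cdots\lambda_{N-p^i-p(\nu-1)}\;s_i^{-N}\prod_{j\neq i}s_j^{\,p}.$$
Choose $c_i\in E_i\otimes k$ whose coordinates, in a basis of $E_i$, are linearly independent over $\Fm_q$.
For a power $n$ of $p$, we write $y^{(n)}$ for the result of raising the coordinates of $y$ to the $n$-th power.
Put $X_i=(c_if_i)^{(r^i)}$ and, for a representation $\rho$,
$$A_\rho=\bigl(1+\rho(X_0)\bigr)\bigl(1+\rho(X_1)\bigr)\cdots\bigl(1+\rho(X_{\nu-1})\bigr).$$
By \cite{Lan}, the equation $g^{(q)}=gA_\rho$, with $g$ invertible, defines a torsor under
$(B\otimes\Fm_q)^\times$ over the complement of the $D_i$. The group acts by left multiplication. Along $Z$ we
have $A_\rho=1$, so the torsor has the section $g=1$ there.

\begin{nota}
Let $V_\rho$ be the normalization of $\Pm^3$ in the connected component of the torsor which contains this
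section. Let $Z_\rho\subset V_\rho$ be the closure of the section. Put $W_J=V_{\alpha_J}$, and write $h$ instead
of $g$ on $W_J$.
\end{nota}

\begin{lemma}\label{lem-W}
The Galois group of $W_J\to\Pm^3$ is $G_J$. It fixes every point above $\bigcap_{i\in J}D_i$.
\end{lemma}

\begin{proof}
The Galois group is contained in $G_J$, and $W_J$ dominates $W_{\{i\}}$ for $i\in J$. The latter is given by
$u^{(q)}-u=X_i$ and is unramified outside $D_i$. By the choice of $c_i$, a non-trivial character of $G_i$ gives an
Artin--Schreier equation equivalent to $v^p-v=cf_i$ with $c\in k^\times$. As $p\nmid N$, the inertia group of
$W_{\{i\}}$ along $D_i$ is all of $G_i$. Hence the stabilizer of a point above $\bigcap_{i\in J}D_i$ maps onto the
abelianization of the $p$-group $G_J$, and so equals $G_J$.
\end{proof}

\begin{propo}\label{prop-local}
Let $P$ be a point of $V_\rho$ not above $o$, and let $J$ be the set of $i$ such that $P$ lies above $D_i$.
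\begin{enumerate}
\item The stabilizer of $P$ is $\theta\rho(G_J)\theta^{-1}$ for some $\theta\in(B\otimes k)^\times$. If
$P\in Z_\rho$, we may take $\theta=1$.
\item \'Etale locally at $P$, the cover $V_\rho$ is isomorphic to $W_J/\ker(\rho|_{G_J})$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $W\subset W_J$ be the open set where $s_l\neq0$ for all $l\notin J$. We claim that
$$A'=\rho(h)\,A_\rho\,\rho(h^{(q)})^{-1}$$
is regular and invertible on $W$. By normality it suffices to check this at a divisorial valuation $v$ above
$D_i$, with $i\in J$. Normalize $v$ so that $D_i$ has multiplicity one.

Let $u$ be the component of $h$ in $E_i$. Then $u^{(q)}-u=X_i$. The coordinates of $u$, of $u^{(q)}$ and of
$X_j$ for $j\neq i$ have valuations
$$-Nr^{i-\nu},\qquad -Nr^i,\qquad pr^j .$$
In any representation $\sigma$, which we omit from the notation, we have $1+X_i=(1-u)(1+u^{(q)})$. Therefore
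$$(1+u)A_\sigma(1+u^{(q)})^{-1}
=\prod_{j<i}(1+X_j+uX_j-X_ju)\ \prod_{j>i}(1+X_j+u^{(q)}X_j-X_ju^{(q)}).$$
Since $r\geq N$, every factor on the right is $v$-integral. Each factor is also unipotent, so its inverse is
$v$-integral.

Take $\sigma=\alpha_J$. Then $h'=h(1+u)^{-1}$ solves a Lang equation whose coefficient is integral and
invertible. Lang's map is finite, so $h'$ is integral and invertible. Now take $\sigma=\rho$ and write
$$A'=\rho(h')\cdot(1+u)A_\rho(1+u^{(q)})^{-1}\cdot\rho(h'^{(q)})^{-1}.$$
This proves the claim.

The substitution $g'=g\rho(h)^{-1}$ now identifies the normalized pullback of the torsor to $W$ with the finite
\'etale cover $g'^{(q)}=g'A'$. An element $(\gamma,\delta)$ of $(B\otimes\Fm_q)^\times\times G_J$ sends $g'$ to
$\gamma g'\rho(\delta)^{-1}$. Choose a point above $P$, and let $\theta$ be the value of $g'$ there. By Lemma
\ref{lem-W}, its stabilizer consists of the pairs $(\theta\rho(\delta)\theta^{-1},\delta)$ with $\delta\in G_J$.
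Dividing by $G_J$ gives both assertions. If $P\in Z_\rho$, we choose the point on the closure of the section
$g=h=1$, where $g'=1$.
\end{proof}

\begin{corol}\label{cor-etale}
Suppose that $\rho$ is obtained from $\rho'$ by an algebra homomorphism, and that $\rho$ and $\rho'$ have the
same kernel on $G_J$ whenever $|J|\leq2$. Then $V_{\rho'}\to V_\rho$ is \'etale away from $o$.
\end{corol}

\begin{proof}
Corresponding points have stabilizers of the same order.
\end{proof}

\subsection{Singularities of a plane section}\label{para-sing}

We first make $W_J$ explicit for $J=\{i,j\}$ with $i\to j$. Write $h=1+u+w+z$, with components in $E_i$, $E_j$
and $E_i\otimes E_j$. Then $z^{(q)}-z$ equals $u^{(q)}\otimes X_j$ if $i<j$, and $u\otimes X_j$ if $j<i$. Replace
$u,w,z$ by $u^{(r^i)},w^{(r^j)},z^{(r^j)}$, which does not change the \'etale cover. We find that $W_J$ is the
normalized pullback, under $(x,y)=(f_i,f_j)$, of the \'etale cover $\Sigma\to\Am^2$ given by
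$$u^{(q)}-u=c_i\,x,\qquad w^{(q)}-w=c_j\,y,\qquad z^{(q)}-z=u^{(r^e)}\otimes c_j\,y .$$
Here $0<e<\nu$ and $e\equiv i-j \bmod\nu$.

The first equation defines a smooth connected one-dimensional subgroup of a vector group, that is, an additive
line. Let $\xi$ be a coordinate on it. Then $x=\varphi(\xi)$ for a separable $\Fm_q$-linear polynomial $\varphi$
of degree $q^{d_i}$, and the coordinates of $u$ are $\Fm_q$-linear polynomials of degree $q^{d_i-1}$.

The cover of the $(\xi,y)$-plane by $\Sigma$ is abelian of exponent $p$. Its quotients of degree $p$ have equations
\begin{equation}\label{eq-gamma}
v^p-v=\gamma(\xi)\,y,
\end{equation}
where $\gamma$ is a linear combination of $1$ and of the $\xi^{r^l}$ with $0<l<\nu d_i$. We have $\gamma\neq0$.
Indeed $u$ runs through $E_i\otimes\Fm_q$ when $\xi$ runs through the roots of $\varphi$, and the coordinates of
$c_j$ are independent over $\Fm_q$. It follows that the geometric generic fibre of $\xi:\Sigma\to\Am^1$ is
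connected, so it too is an additive line.

\begin{propo}\label{prop-sing}
The scheme $S_\rho=V_\rho\times_{\Pm^3}\Pi$ is a connected normal surface, and $V_\rho$ is Cohen--Macaulay along
it. Every resolution of singularities $X\to S_\rho$ induces an isomorphism $\pi_1(X)\simeq\pi_1(S_\rho)$.
\end{propo}

\begin{proof}
Consider a point of $\Pi$, and let $J$ be the set of $i$ such that $D_i$ contains it. The planes $Z$, $D_i$ and
$\{\lambda_n=0\}$, for $n\geq1$, cut out lines in general position on $\Pi$. Since $N$ and $m$ are prime to $p$,
we can absorb units into \'etale local coordinates. We obtain coordinates, one of which is an equation of $\Pi$,
such that in terms of the other two
\begin{align}
f_i&=\eta^\alpha s^{-N}\ \text{ with }\alpha\in\{0,1,p^i\} &&\text{if }J=\{i\},\label{eq-one}\\
f_i&=t^ps^{-N},\quad f_j=s^pt^{-N} &&\text{if }J=\{i,j\}.\label{eq-two}
\end{align}
By Proposition \ref{prop-local}, $V_\rho$ is then \'etale locally the product of a normal surface and a line. This
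gives the normality and the Cohen--Macaulay property. The surface $S_\rho$ is connected because it is an ample
divisor.

For the last assertion, proper base change reduces us to showing that the fibres of $X\to S_\rho$ are simply
connected. A connected proper curve with $H^1(\,\cdot\,,\Qm_\ell)=0$ is homeomorphic to a tree of projective
lines, so it is enough to prove this vanishing. We use three observations, in which $H^1$ has coefficients in
$\Qm_\ell$.

\smallskip
(a) Let $K$ be a point or a proper curve on a normal surface $T$. The $H^1$ of the preimage of $K$ in a resolution
does not depend on the resolution. Call it $H(T,K)$. If $T'\to T$ is a finite Galois cover of normal surfaces and
$K'$ is the preimage of $K$, then $H(T,K)$ is the space of invariants in $H(T',K')$. To see this, divide an
equivariant resolution of $T'$ by the group. We may arrange that the quotient lies between two resolutions of $T$,
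and proper maps with connected fibres are injective on $H^1$.

\smallskip
(b) The $H^1$ of a proper curve maps onto the $H^1$ of every closed subset.

\smallskip
(c) Let $\chi_0=\eta^{n}\tau^{-n'}$, with $n'>0$ and $\gcd(n,n')=1$. Let $k(v)$ be a finite extension of
$k(\chi_0)$. Then the fibre $\eta=0$ of a regular model of $k(\eta,\tau,v)$, proper over the $\eta$-line, has
$H^1=0$. Indeed, complete $\chi_0$ to a basis $\chi_0,\chi$ of the monomials in $\eta,\tau$, with
$\eta=\chi_0^{c}\chi^{n'}$. The field is $k(v,\chi)$. On a compactified model on which $v$ is a morphism, a curve along
which $\eta$ vanishes either lies in a fibre of the ruling $v$ or is the section $\chi=0$. A union of fibres and one
section has $H^1=0$, and we apply (b).

\smallskip
By (a) and Proposition \ref{prop-local}, it suffices to treat $W_J$. In case \eqref{eq-one} the surface is smooth
if $\alpha=0$. Otherwise we apply (c) with $\chi_0=f_i$, and then (b).

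Consider case \eqref{eq-two}, with $i\to j$. Complete $f_i$ to a basis $f_i,\tau$ of the monomials in $s,t$, such
that $f_j=f_i^\kappa\tau^{-m}$. Comparing exponents gives $N\kappa\equiv-p$ and $p\kappa\equiv-N$ modulo $m$. Hence
$\kappa^2\equiv1\bmod m$. Moreover $s$ is the product of $\tau^p$ and a power of $f_i$. So every curve above $s=t=0$
lies above
$$K=\{\tau=0\}\cup\{\varphi(\xi)=0\}\cup\{\xi=\infty\}\ \subset\ \Pm^1_\xi\times\Pm^1_\tau .$$
Our function field is an abelian extension of $k(\xi,\tau)$ of exponent $p$, and $H^1(K)=0$. By (a) and (b), it
suffices to show that the preimage of $K$ has $H^1=0$ in a resolution of each quotient of degree $p$. By
\eqref{eq-gamma}, such a quotient is
$$v^p-v=\phi(\xi)\,\tau^{-m},\qquad\text{where }\phi=\gamma\,\varphi^\kappa .$$

The order of $\phi$ is $\kappa$ or $\kappa+r^l$ at a root of $\varphi$. It is $0$ or $r^l$ at any other finite
point. At infinity it is $-\kappa r^{\nu d_i}$ or $-\kappa r^{\nu d_i}-r^l$. In all cases $0<l<\nu d_i$. Modulo a
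prime factor of $m$ we have $\kappa\equiv\pm1$. So by \eqref{eq-coprime}, the divisor of $\phi$ contains infinity
and the roots of $\varphi$, and all its multiplicities are prime to $m$.

The cover is totally ramified along $\tau=0$, and its normalization is smooth there outside the fibres over the
divisor of $\phi$. The preimage of $K$ is therefore contained in the union of these fibres and one section of the
map to $\Pm^1_\xi$. \'Etale locally on $\Pm^1_\xi$, we can absorb a unit into $\tau$ and put the equation in the form
$v^p-v=\eta^n\tau^{-m}$, with $\gcd(n,m)=1$. By (c) each of these fibres has $H^1=0$, and so does their union with
the section.
\end{proof}

\section{Fundamental groups of the plane sections}

Corollary \ref{cor-etale} produces \'etale covers of $S_\rho$. To bound all of its covers we proceed in two steps:
\begin{itemize}
\item we show in \S\ref{para-amalgam} that their Galois groups over $\Pi$ are quotients of $\Gamma_\rho$;
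\item we show in \S\ref{para-steinberg} that, for suitable data, $\Gamma_\rho$ is a quotient of a Steinberg group.
\end{itemize}
The first step needs a purity statement at the points $Z\cap D_i\cap D_j$, with which we begin. We use the following
theorems of Grothendieck.
\begin{itemize}
\item[(G1)] \cite[XII 3.4, 3.5]{SGA2}. Let $S$ be an effective ample Cartier divisor on a normal projective variety
$V$, and assume that $V$ has depth at least $3$ at the points of $S$. Then restriction is an equivalence from germs of
finite \'etale covers of Zariski neighbourhoods of $S$ to finite \'etale covers of $S$. If $V$ is smooth, then
$\pi_1(S)\simeq\pi_1(V)$.
\item[(G2)] \cite[XIII 2.3]{SGA2}. An effective ample divisor on an irreducible projective threefold stays connected
after finitely many points are removed.
\item[(G3)] \cite[XIII 2.1]{SGA2}. In a complete noetherian local domain of dimension $3$, every hypersurface has
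connected punctured spectrum.
\end{itemize}

\subsection{Purity at the crossing points}

\begin{lemma}\label{lem-pure}
Let $J=\{i,j\}$ with $i\to j$, and let $\OC$ be the completed local ring of $W_J$ at the point above
$Z\cap D_i\cap D_j$. Then the punctured spectrum $U$ of $\OC$ is simply connected.
\end{lemma}

\begin{proof}
After absorbing units, we have local coordinates $a,s,t$ with
$$f_i=a^\alpha t^ps^{-N},\qquad f_j=a^\beta s^pt^{-N},\qquad \alpha=p^i,\quad\beta=p^j .$$
Give $a,s,t$ the weights $m$, $\alpha N+\beta p$ and $\alpha p+\beta N$. Up to sign, these are the $2\times2$ minors
of the matrix of exponents. Modulo a prime factor of $m$ we have $N\equiv\pm p$, so by \eqref{eq-coprime} the first
weight is prime to each of the other two. Hence $f_i$ and $f_j$ form a basis of the monomials of weight zero.

Thus $\OC$ is the completion of a graded normal domain $\AC$, finite over $k[a,s,t]$, and $\Proj\AC$ has function
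field $k(\Sigma)$. The irreducible components of $\{a=0\}$ in $\Spec\AC$ map isomorphically to the $(s,t)$-plane, and
they meet only along the axes. Let $Y\to U$ be a connected Galois \'etale cover with group $\Delta$, and let $\OC'$ be
the normalization of $\OC$ in $Y$. We must show that $\Delta=1$.

\smallskip
\emph{The action of $k^\times$ lifts to $\OC'$.} By (G3), every connected \'etale cover of $U$ stays connected over
$U_0=U\cap\{a=0\}$. So restriction to $U_0$ is fully faithful. The punctured formal plane is simply connected. Hence
$Y|_{U_0}$ is a union of copies of it, glued along punctured axes. Let $k^\times$ act on each copy through its action
on the plane. This action respects the gluing and commutes with $\Delta$. By full faithfulness it comes from an action
on $Y$, and so on $\OC'$, which commutes with $\Delta$.

\smallskip
\emph{The ring $\OC'$ is the completion of a graded ring.} Every element of $k^\times$ has finite order prime to $p$.
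So $k^\times$ acts diagonalizably on each quotient of $\OC'$ by a power of its maximal ideal. It follows that $\OC'$ is
generated as an $\OC$-module by a finite $\Delta$-stable set of eigenvectors.

If $b$ is an eigenvector, the coefficients of $\prod_{\delta\in\Delta}(T-\delta b)$ are eigenvectors in $\OC$ or zero,
so they are homogeneous elements of $\AC$. The constant term shows that the $|\Delta|$-th power of the character of $b$
is $\lambda\mapsto\lambda^n$ for an integer $n\geq0$. Since $\mathrm{End}(k^\times)=\prod_{\ell\neq p}\Zm_\ell$, the
character of $b$ is $\lambda\mapsto\lambda^{n'}$ with $n'\in\Zm[1/p]$ and $n'\geq0$.

Our eigenvectors therefore generate a graded domain $\AC'$, finite over $\AC$. The surjection
$\AC'\otimes_\AC\OC\to\OC'$ is bijective, because its kernel is a closed $k^\times$-stable ideal which contains no
non-zero homogeneous element. So $\Spec\AC'\to\Spec\AC$ is a $\Delta$-torsor away from the vertex.

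\smallskip
\emph{The graded cover is trivial.} Let $P'$ be a point of $\Spec\AC'$ other than the vertex, and let $P$ be its
image in $\Spec\AC$. The stabilizer in $\Delta$ of the class of $P'$ in $\Proj\AC'$ is isomorphic to
$\Stab_{k^\times}(P)/\Stab_{k^\times}(P')$. Its order is thus prime to $p$. It is trivial if $a\neq0$ and
$(s,t)\neq(0,0)$ at $P$, because the weights are coprime. It is also trivial if $a=0$ at $P$, because $P'$ then lies
on a $k^\times$-stable copy of the plane.

So the function field $L$ of $\Proj\AC'$ is Galois over $k(\Sigma)$ with group $\Delta$, and all inertia groups of
valuations have order prime to $p$. A valuation with non-trivial inertia has its centre above $s=t=0$, where $f_if_j$
has a pole. By purity of the branch locus, $L$ defines an \'etale cover of the smooth surface $\Sigma$.

This cover is tame on the geometric generic fibre of $\xi$, which is an affine line. It is therefore trivial on that
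fibre, and $L$ is obtained from a finite Galois extension of $k(\xi)$. Finally, consider the section
$\{y=w=z=0\}$ of $\xi$. It is a divisor of $\Sigma$ along which $f_i$ is a unit and $f_j$ vanishes. Its centre on
$\Proj\AC$ is a closed point above $a=s=0$, where $\Proj\AC'\to\Proj\AC$ is \'etale. So this divisor splits completely
in $L$. Its residue field is $k(\xi)$, and we conclude that $L=k(\Sigma)$.
\end{proof}

\subsection{\'Etale covers and amalgams}\label{para-amalgam}

\begin{propo}\label{prop-amalgam}
The Galois group of $S_\rho\to\Pi$ is $Q_\rho$. If $Y\to S_\rho$ is a connected finite \'etale cover which is Galois
over $\Pi$, then the Galois group of $Y\to\Pi$ is a quotient of $\Gamma_\rho$.
\end{propo}

\begin{proof}
Let $\sigma=\rho\times\alpha_\Omega$. This representation is faithful on $G_J$ for $|J|\leq2$. By Proposition
\ref{prop-local} and Lemma \ref{lem-pure}, the punctured completed local schemes of $V_\sigma$ above the points
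$Z\cap D_i\cap D_j$ are simply connected.

Let $Y'$ be a connected component of $Y\times_{S_\rho}S_\sigma$. It is \'etale over $S_\sigma$, and Galois over $\Pi$
with a group $Q$. By Proposition \ref{prop-sing} and (G1), it extends to an \'etale cover of a neighbourhood of
$S_\sigma$ in $V_\sigma$, and the action of $Q$ extends as well. Let $\overline Y$ be the normalization of $V_\sigma$ in
this cover. Then $\overline Y/Q=\Pm^3$. Since $S_\sigma$ is ample, $\overline Y\to V_\sigma$ is \'etale outside a finite
set. By Lemma \ref{lem-pure}, it is \'etale above the points $Z\cap D_i\cap D_j$.

The surface $Z_\sigma$ is isomorphic to $\Pm^2$, which stays simply connected when finitely many points are removed.
So the preimage of $Z$ in $\overline Y$ has $|Q|$ irreducible components. They are permuted simply transitively by $Q$,
and each maps isomorphically to $Z$. Choose one of them, $Z_1$, above $Z_\sigma$.

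Let $Q_i$ be the pointwise stabilizer of the line in $Z_1$ above $Z\cap D_i$. Let $Q_{ij}$ be the stabilizer of the
point of $Z_1$ above $Z\cap D_i\cap D_j$. At a point where $\overline Y\to V_\sigma$ is \'etale, the stabilizer maps
isomorphically to the stabilizer of the image point. So Proposition \ref{prop-local} gives isomorphisms
$$Q_i\simeq G_i,\qquad Q_{ij}\simeq G_{\{i,j\}},$$
compatible with the inclusions and with the maps to $(B\otimes\Fm_q)^\times$.

If $Z_1$ and $\gamma Z_1$ meet along a curve and $\gamma\neq1$, then $\gamma$ fixes this curve pointwise. The curve then
lies above some $D_i$, and $\gamma\in Q_i$. By (G2), any two components are joined by a chain in which consecutive
members meet along a curve. Hence the $Q_i$ generate $Q$. In particular the Galois group of $S_\rho\to\Pi$ is generated
by the $\rho(G_i)$.

It remains to show that an element $\delta\in Q_{ij}$ with $\rho(\delta)=1$ acts trivially on $Y$. By Proposition
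\ref{prop-local} and Lemma \ref{lem-W}, $Q_{ij}$ fixes pointwise a curve of $\overline Y$ above the line $D_i\cap D_j$.
This curve meets the preimage $Y'$ of $\Pi$. So $\delta$ has a fixed point on $Y'$, and hence on $Y$. It acts on $Y$ as
a deck transformation of the connected \'etale cover $Y\to S_\rho$, so it acts trivially.
\end{proof}

\subsection{Steinberg relations}\label{para-steinberg}

From now on we assume that the tournament has the following property: given three distinct vertices, and a direction
for each of them, at least five other vertices are joined to them in these directions. A random tournament has this
property with probability tending to one as $\nu\to\infty$.

We write $[x,y]=xyx^{-1}y^{-1}$. The Steinberg group $\St_\nu(R)$ of a ring $R$ has generators $x_{uv}(b)$, for distinct
$u,v\in\Omega$ and $b\in R$. Its relations say that $x_{uv}$ is additive, that
$$[x_{uv}(b),x_{yz}(c)]=1\quad\text{if }v\neq y\text{ and }u\neq z,$$
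and that
$$[x_{uv}(b),x_{vy}(c)]=x_{uy}(bc)\quad\text{if }u\neq y .$$
It maps onto the group $\EL_\nu(R)$ generated by the elementary matrices. For an additive subgroup $L\subset R$
containing $1$, let $\St_\nu(L)$ be the group defined by those generators and relations in which all entries lie in $L$.

\begin{lemma}\label{lem-tournament}
Let $\Gamma$ be a group with elements $x_{uv}(b)$, for $u\to v$ and $b\in L$. Assume that they satisfy all the defining
relations of $\St_\nu(L)$ which involve only such elements. Then they come from a homomorphism $\St_\nu(L)\to\Gamma$.
\end{lemma}

\begin{proof}
We use the following identity. If $[x,z]=1$, and $[y,z]$ commutes with $z$ and with $[x,y]$, then
\begin{equation}\label{eq-HW}
[[x,y],z]=[x,[y,z]].
\end{equation}
It follows from $x[y,z]x^{-1}=[[x,y]y,z]$. In what follows, all entries are assumed to lie in $L$.

Let $u\neq v$. Take $w,w'$ with $u\to w\to v$, $u\to w'\to v$ and $w\to w'$. Applying \eqref{eq-HW} to $x_{uw}(b)$,
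$x_{ww'}(c)$ and $x_{w'v}(c')$ gives
$$[x_{uw}(b),x_{wv}(cc')]=[x_{uw'}(bc),x_{w'v}(c')].$$
With $c=1$, this shows that $[x_{uw}(b),x_{wv}(c')]$ does not depend on the choice of $w$ with $u\to w\to v$. We define
$x_{uv}(b)=[x_{uw}(b),x_{wv}(1)]$, which agrees with the given element if $u\to v$. With $c'=1$, we get
$[x_{uw}(b),x_{wv}(c)]=x_{uv}(bc)$ whenever $u\to w\to v$.

Suppose $v\neq y$ and $u\neq z$. Write $x_{uv}(b)$ and $x_{yz}(c)$ as commutators, using two distinct intermediate
vertices outside $\{u,v,y,z\}$. The two factors of the first commute with the two factors of the second. So $x_{uv}(b)$
and $x_{yz}(c)$ commute. The additivity of $x_{uv}$ now follows from its definition.

Finally let $u,v,y$ be distinct. If $v\to y$, choose $w$ with $u\to w$, $w\to v$ and $w\to y$. Then \eqref{eq-HW},
applied to $x_{uw}(b)$, $x_{wv}(1)$ and $x_{vy}(c)$, gives $[x_{uv}(b),x_{vy}(c)]=x_{uy}(bc)$. In general choose
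$w\neq u$ with $v\to w\to y$. Apply \eqref{eq-HW} to $x_{uv}(b)$, $x_{vw}(c)$ and $x_{wy}(1)$, and use the previous case
twice.
\end{proof}

Let $R$ be a non-zero finitely presented associative $\Fm_p$-algebra, and let $L_d\subset R$ be the span of the words of
length at most $d$ in its generators. Take
$$E_i=\bigoplus_{i\to j}L_d\,e_{ij}\ \subset\ M_\nu(R),$$
where the $e_{ij}$ are the matrix units. Then $E_iE_j=0$ unless $i\to j$. So every finite quotient $\overline R$ of $R$
gives a representation in $M_\nu(\overline R)$. The integer $q$ of Notation \ref{nota-const} depends on $d$, so we need
a statement which is uniform in $q$.

\begin{propo}\label{prop-steinberg}
There is an integer $d\geq1$ with the following property. For every power $q$ of $p$ and every finite quotient
$\overline R$ of $R$, the corresponding group $\Gamma_\rho$ is a quotient of $\St_\nu(R\otimes\Fm_q)$. Moreover
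$Q_\rho=\EL_\nu(\overline R\otimes\Fm_q)$.
\end{propo}

\begin{proof}
By Krsti\'c and McCool \cite{KM}, the Steinberg group $\St_\nu$ of a finitely presented ring is finitely presented for
$\nu\geq4$. We apply this to $R[T]$. Put $L'_d=\sum_{n\leq d}L_dT^n$. Then $\St_\nu(R[T])$ is the direct limit of the
groups $\St_\nu(L'_d)$. So for some $d$ there is a homomorphism $\St_\nu(R[T])\to\St_\nu(L'_d)$ which sends $x_{uv}(b)$
to $x_{uv}(b)$ for all $b\in L'_1$. Fix this $d$.

The group $\Gamma_\rho$ is generated by the elements $x_{uv}(b)=1+be_{uv}\in G_u$, for $u\to v$ and
$b\in L_d\otimes\Fm_q$. Each Steinberg relation among them involves at most two of the groups $G_i$, so it holds in
$\Gamma_\rho$. By Lemma \ref{lem-tournament}, we get a surjection $\St_\nu(L_d\otimes\Fm_q)\to\Gamma_\rho$. Send $T$ to a
generator $\vartheta$ of the field $\Fm_q$, and compose to obtain $\psi:\St_\nu(R[T])\to\Gamma_\rho$.

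By induction on $n$ and on the length of $b$, the commutator relations give
$\psi(x_{uv}(bT^n))=x_{uv}(b\vartheta^n)$ for all $n\geq0$ and all words $b$ of length at most $d$. So $\psi$ is
surjective, and it kills $x_{uv}(\mu(T))$, where $\mu$ is the minimal polynomial of $\vartheta$. Hence it factors through
$\St_\nu(R\otimes\Fm_q)$. The composite of $\psi$ with $\Gamma_\rho\to Q_\rho$ agrees on generators with the natural map to
$\EL_\nu(\overline R\otimes\Fm_q)$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{lem-order}
Assume that every non-zero finite quotient of the ring $R\otimes\Fm_q$ is local with residue field $\Fm_q$. Then the
order of every finite quotient of $\St_\nu(R\otimes\Fm_q)$ divides $p^n\,|\SL_\nu(\Fm_q)|$ for some $n$.
\end{lemma}

\begin{proof}
By the Steinberg relations, the set of $b$ such that $x_{uv}(b)$ dies in the given quotient is a two-sided ideal of
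finite index, independent of $(u,v)$. So the quotient factors through $\St_\nu(C)$ for a finite quotient ring $C$, which
we may assume to be non-zero.

The kernel of $\St_\nu(C)\to\EL_\nu(C)$ is central. Indeed a finite ring has stable rank one, so by \cite{vdK} this
kernel injects into $K_2(C)$, which is central in the stable Steinberg group. As $\St_\nu(C)$ is perfect, the kernel is a
quotient of $H_2(\EL_\nu(C),\Zm)$.

Now $\EL_\nu(C)$ is an extension of $\SL_\nu(\Fm_q)$ by a finite $p$-group, and $H_2(\SL_\nu(\Fm_q),\Zm)=0$ for
$\nu\geq5$ by \cite{Ste}. By the Hochschild--Serre spectral sequence, $H_2(\EL_\nu(C),\Zm)$ is a finite $p$-group. The
lemma follows.
\end{proof}

\subsection{Main result}\label{para-main}

\begin{thm}[Ivanov-Pogodaev and Kanel-Belov \cite{IK}]
There is an infinite finitely presented semigroup with zero which satisfies the identity $x^9=0$.
\end{thm}

Let $\NC$ be such a semigroup. Let $R$ be its semigroup algebra over $\Fm_p$, with a unit adjoined and with the zero of
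$\NC$ identified with $0$. This algebra is finitely presented. Let $I\subset R$ be the ideal spanned by $\NC$.

\begin{lemma}\label{lem-nil}
The algebras $R/I^n$ are finite, and their size tends to infinity. Every non-zero finite quotient of $R\otimes\Fm_q$ is
local with residue field $\Fm_q$.
\end{lemma}

\begin{proof}
Let $\NC'$ be a finitely generated semigroup with zero in which every element is nilpotent. We claim that
$\NC'^{\,n}=\NC'^{\,n+1}$ implies $\NC'^{\,n}=0$. Indeed, each word $b$ of length $n$ in the generators can then be written
$b=cb_1$, with $c\in\NC'$ and with $b_1$ again a word of length $n$. There are finitely many such words, so by iterating
we reach a word $b'$ with $b'=c'b'$. As $c'$ is nilpotent, $b'=0$, and hence $b=0$.

Since $\NC$ is infinite, the sequence $\NC^n$ is therefore strictly decreasing. This gives the first assertion. In a finite
quotient of $R\otimes\Fm_q$ the image of $\NC$ is finite, so by the claim it is nilpotent. The image of $I\otimes\Fm_q$ is
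then a nilpotent ideal, which gives the second assertion.
\end{proof}

\begin{thm}\label{thm-main}
For every prime $p$, there is a smooth projective geometrically connected surface $X$ over $\Fm_p$ such that
$\pi_1(X_{\overline\Fm_p})$ is an infinite pro-$p$ group.
\end{thm}

\begin{proof}
We first work over $k$. Take $R$ as above, then $d$ as in Proposition \ref{prop-steinberg}, and then $q$ as in Notation
\ref{nota-const}. For $n\geq1$ let $\rho_n$ be the representation in $M_\nu(R/I^n)$, and put $S_n=S_{\rho_n}$. By
Propositions \ref{prop-amalgam} and \ref{prop-steinberg}, $S_n$ is a connected Galois cover of $\Pi$ with group
$\EL_\nu((R/I^n)\otimes\Fm_q)$. By Lemma \ref{lem-nil}, the order of this group tends to infinity.

The kernels of $\rho_n$ on the finite groups $G_J$, for $|J|\leq2$, decrease with $n$. They are therefore constant for
$n\geq n_0$, say. By Corollary \ref{cor-etale}, the covers $S_n\to S_{n_0}$ with $n\geq n_0$ are \'etale. So
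$\pi_1(S_{n_0})$ is infinite.

Let $Y\to S_{n_0}$ be a connected finite \'etale cover. Its Galois closure over $\Pi$ is still \'etale over $S_{n_0}$, so
assume that $Y$ is Galois over $\Pi$, with group $Q$. By Propositions \ref{prop-amalgam} and \ref{prop-steinberg}, $Q$ is
a quotient of $\St_\nu(R\otimes\Fm_q)$. By Lemmas \ref{lem-nil} and \ref{lem-order}, its order divides a power of $p$ times
$|\SL_\nu(\Fm_q)|$. On the other hand, the degree of $S_{n_0}\to\Pi$ is divisible by $|\SL_\nu(\Fm_q)|$. So the degree of
$Y\to S_{n_0}$ is a power of $p$. Hence $\pi_1(S_{n_0})$ is a pro-$p$ group. By Proposition \ref{prop-sing}, a projective
resolution $X_0$ of $S_{n_0}$ has the same fundamental group.

The surface $X_0$ is defined over a finite field. Its Weil restriction to $\Fm_p$ is smooth and projective, and over $k$ it
is a product of conjugates of $X_0$. Its geometric fundamental group is thus a finite power of $\pi_1(X_0)$. By Poonen's
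Bertini theorem \cite{Poo}, we can cut it down to a surface $X$ by successive smooth hypersurface sections defined over
$\Fm_p$. By (G1), this does not change the geometric fundamental group.
\end{proof}

By extension of scalars, the theorem gives such a surface over every algebraically closed field of characteristic $p$.
It has infinitely many connected finite \'etale covers. None of them has a non-trivial connected Galois \'etale cover of
degree prime to $p$, so they all have trivial Albanese variety. For $\ell\neq p$, every $\ell$-adic local system on the
surface has finite monodromy, because a pro-$p$ subgroup of a compact $\ell$-adic Lie group is finite.

\begin{thebibliography}{SGA2}

\bibitem[Ara]{Ara} D. Arapura, \emph{Restrictions on the prime to $p$ fundamental group of a smooth projective
variety}, Compositio Math. 151 (2015).

\bibitem[Che]{Che} P. Chenal, \emph{A proper arithmetic surface with infinite \'etale fundamental group},
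arXiv:2610.05972.

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices},
Invent. Math. 179 (2010).

\bibitem[ESS]{ESS} H. Esnault, M. Shusterman and V. Srinivas, \emph{Finite presentation of the tame fundamental
group}, Selecta Math. 28 (2022).

\bibitem[ESSt]{ESSt} H. Esnault, V. Srinivas and J. Stix, \emph{An obstruction to lifting to characteristic $0$},
Algebraic Geometry 10 (2023).

\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry},
Lecture Notes in Math. 862, Springer, 1981.

\bibitem[Har]{Har} D. Harbater, \emph{Mock covers and Galois extensions}, J. Algebra 91 (1984).

\bibitem[HW]{HW} W. Hu and P. Wu, \emph{Projective surfaces with infinite fundamental group and trivial profinite
completion}, arXiv:2611.17847.

\bibitem[IK]{IK} I. A. Ivanov-Pogodaev and A. Ya. Kanel-Belov, \emph{Construction of infinite finitely presented
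nilsemigroup}, Doklady Math. 101 (2020); full version arXiv:1412.5221.

\bibitem[vdK]{vdK} W. van der Kallen, \emph{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).

\bibitem[KM]{KM} S. Krsti\'c and J. McCool, \emph{Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141
(1999).

\bibitem[Lan]{Lan} S. Lang, \emph{Algebraic groups over finite fields}, Amer. J. Math. 78 (1956).

\bibitem[Nor]{Nor} M. V. Nori, \emph{Unramified coverings of the affine line in positive characteristic}, in
Algebraic Geometry and its Applications, Springer, 1994.

\bibitem[Poo]{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$},
Symposium Internacional de Topolog\'ia Algebraica, Mexico, 1958.

\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de
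Lefschetz locaux et globaux}, Documents Math. 4, Soc. Math. France, 2005.

\bibitem[Ste]{Ste} R. Steinberg, \emph{Generators, relations and coverings of algebraic groups, II}, J. Algebra 71
(1981).

\end{thebibliography}

\end{document}
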